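\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Hyperbolic Lattices in Dimensions 5 and 8\\ That Are Not Profinitely Rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n=5$ or $n=8$. We show that the integral Lorentz group $\OO(n,1;\ZZ)$ has a finite index subgroup $\Gamma$ containing infinitely many pairwise non-isomorphic finitely generated subgroups $L$ for which $\widehat L\to\widehat\Gamma$ is an isomorphism of profinite completions. Hence the fundamental group of a finite volume real hyperbolic manifold need not be determined by its finite quotients among finitely generated residually finite groups. It also need not be Grothendieck rigid, in contrast with dimensions $2$ and $3$.

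The subgroups come from a criterion on the colorings of the sides of a right-angled polyhedron. We verify the criterion by hand for two polyhedra, built from the Hurwitz order and from the $E_8$ lattice.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the finite quotients of lattices in the isometry group of real hyperbolic space $\Hcal^n$. In dimension $3$ these quotients carry a great deal of information, and in some cases they are known to determine the lattice. We give examples in dimensions $5$ and $8$ where they cannot even distinguish a lattice from its own subgroups.

A useful point of comparison is the work of Platonov and Tavgen \cite{PT86}, who found proper fiber products $P$ in a product of two free groups having the same profinite completion as the whole product. Our subgroups are preimages of such fiber products under a map from a lattice onto a product of two free groups. The kernel of this map is not under our control, so neither finite generation nor the statement about completions passes formally to the preimage. We obtain the first from the shape of a fundamental polyhedron. The second needs, in addition, a special choice of $P$.

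In \S\ref{sec:intro-main} we state the main theorem. In \S\ref{sec:intro-colorings} we state the combinatorial criterion behind it and outline the proof. In \S\ref{sec:history} we discuss earlier work.

\subsection{Profinite Rigidity and Grothendieck Pairs}\label{sec:intro-main}

We write $\widehat\Gamma$ for the profinite completion of a group $\Gamma$.

\begin{definition}
Let $\Gamma$ be finitely generated and residually finite.
\begin{enumerate}
\item $\Gamma$ is \emph{profinitely rigid} if every finitely generated residually finite group $L$ with $\widehat L\cong\widehat\Gamma$ is isomorphic to $\Gamma$.
\item A proper finitely generated subgroup $L<\Gamma$ forms a \emph{Grothendieck pair} with $\Gamma$ if the inclusion induces an isomorphism $\widehat L\to\widehat\Gamma$. If there is no such subgroup, $\Gamma$ is \emph{Grothendieck rigid}.
\end{enumerate}
\end{definition}

Let $\OO^+(n,1;\ZZ)$ be the group of integral matrices preserving the form $x_1^2+\dots+x_n^2-x_{n+1}^2$ and the upper sheet of the hyperboloid. It is a non-uniform lattice in $\operatorname{Isom}(\Hcal^n)$.

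\begin{theorem}\label{thm:main}
Let $n=5$ or $n=8$. There is a finite index subgroup $G_0\le \OO^+(n,1;\ZZ)$ with the following property. Every finite index subgroup $\Gamma\le G_0$ contains infinitely many pairwise non-isomorphic finitely generated subgroups $L$, all of infinite index, such that $\widehat L\to\widehat\Gamma$ is an isomorphism.
\end{theorem}

Taking $\Gamma$ torsion-free and orientation preserving gives the following.

\begin{corollary}
There are orientable finite volume hyperbolic manifolds of dimensions $5$ and $8$ whose fundamental groups are neither profinitely rigid nor Grothendieck rigid. The same is true of all their finite covers.
\end{corollary}

\begin{remark}
Our manifolds are not compact, and we do not claim that the groups $L$ are finitely presented. See \S\ref{sec:questions}.
\end{remark}

\subsection{Colorings of Reflection Groups}\label{sec:intro-colorings}

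Let $\Gcal$ be a simple graph, possibly infinite, with vertex set $S$. Its right-angled Coxeter group $W$ is generated by $S$, with relations $s^2=1$ for $s\in S$ and $st=ts$ for adjacent $s,t$. Let $\Lambda$ be a finitely generated group acting on $\Gcal$ with finitely many orbits of vertices, and put $G=W\rtimes\Lambda$. In the applications, $\Gcal$ is the adjacency graph of the sides of a right-angled polyhedron and $\Lambda$ is a group of symmetries of the polyhedron.

\begin{definition}\label{def:admissible}
An \emph{admissible coloring} is a partition
$$S=A_1\sqcup A_2\sqcup A_3\sqcup B_1\sqcup B_2\sqcup B_3\sqcup S_0$$
into $\Lambda$-invariant sets, with all $A_i$ and $B_j$ non-empty, such that the following hold.
\begin{enumerate}
\item[(C1)] No edge joins $A_3$ to $A_1\cup A_2$, and no edge joins $B_3$ to $B_1\cup B_2$.
\item[(C2)] For all $i,j$ the bipartite graph $\Gcal_{ij}$ is connected. Here $\Gcal_{ij}$ has vertex set $A_i\cup B_j$, and its edges are the edges of $\Gcal$ joining $A_i$ to $B_j$.
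\item[(C3)] For all $i,j$ every vertex of $S_0$ has a neighbor in $A_i\cup B_j$.
\end{enumerate}
\end{definition}

\begin{theorem}[Coloring Criterion, \S\ref{sec:pairs}]\label{thm:criterion}
Suppose that an admissible coloring exists. Then $G$ has a subgroup $G_0$ of index $64$ such that every finite index subgroup $\Gamma\le G_0$ contains infinitely many pairwise non-conjugate finitely generated subgroups $L$, all of infinite index, for which $\widehat L\to\widehat\Gamma$ is an isomorphism.
\end{theorem}

Here is the idea. By (C1), the two sets of colors define two homomorphisms $\alpha,\beta$ from $G$ to a virtually free group. Conditions (C2) and (C3) imply that their equalizer is finitely generated (\S\ref{sec:generation}). The same argument, run along the axis of an element $r$, shows that a lift of $(r,1)$ acts on the relevant finite quotients with a period that is at most exponential in the length of $r$. We then take the fiber product over a group with a normal generator that has very short roots of very high degree (\S\ref{sec:short-roots}). These degrees absorb all the periods.

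For lattices we upgrade ``non-conjugate'' to ``non-isomorphic'' in Proposition~\ref{prop:classes}. Theorem~\ref{thm:main} follows from these two results and the two examples in Table~\ref{tab:cases}.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|c|}\hline
Space & Sides of the polyhedron & Adjacency & $\Lambda$ & Reference\\ \hline\hline
$\Hcal^5$ & Hurwitz quaternions & distance $1$ & $12\ZZ^4$ & \S\ref{sec:five}\\ \hline
$\Hcal^8$ & roots of $E_8$ & inner product $1$ & trivial & \S\ref{sec:eight}\\ \hline
\end{tabular}
\caption{Two lattices with admissible colorings.}\label{tab:cases}
\end{table}

\subsection{Previous Work on Profinite Rigidity of Lattices}\label{sec:history}

Grothendieck \cite{Gro70} asked whether a map of finitely presented residually finite groups that induces an isomorphism of profinite completions is an isomorphism. Platonov and Tavgen \cite{PT86} gave finitely generated counterexamples. Their method was developed by Bass and Lubotzky \cite{BL00}, and by Bridson and Grunewald \cite{BG04}, who gave finitely presented ones. These fiber product examples all lie in direct products.

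Reid's survey \cite{Rei18} raises the question of profinite rigidity for lattices in rank one Lie groups. Stover \cite{Sto19} answered it negatively for complex hyperbolic lattices, using Galois conjugate Shimura varieties. For real hyperbolic lattices the known results point the other way. Long and Reid \cite{LR11} proved that finite volume hyperbolic $3$-manifold groups are Grothendieck rigid, and Sun \cite{Sun23} extended this to all finitely generated $3$-manifold groups. Bridson, McReynolds, Reid and Spitler \cite{BMRS20} proved that certain arithmetic Kleinian groups, including the Bianchi group of the Eisenstein integers, are profinitely rigid. To our knowledge, no real hyperbolic lattice in any dimension was known to fail either kind of rigidity.

Other features of dimension $3$ are known to fail in higher dimensions. For example, Sun \cite{Sun19} proved that non-uniform arithmetic lattices in dimension at least $4$ are not subgroup separable. Exotic subgroups of word hyperbolic groups have also been realized inside convex cocompact groups of infinite covolume; see \cite{Kap05} and the recent preprints \cite{Dul26,Pre26}.

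Our proof of finite generation is an instance of Bestvina--Brady Morse theory \cite{BB97}. The use of colorings to run this theory on right-angled Coxeter groups is due to Jankiewicz, Norin and Wise \cite{JNW21}. Italiano, Martelli and Migliorini \cite{IMM24} applied it to hyperbolic polytopes up to dimension $8$. Those papers treat maps to $\ZZ$, while we treat maps to a product of two virtually free groups. The polytope of \S\ref{sec:eight} appears in \cite{ALR01,PV05}.

\section{Background on Fiber Products}

\subsection{The Platonov--Tavgen Criterion}\label{sec:PT}

Let $L\le\Gamma$. The map $\widehat L\to\widehat\Gamma$ is surjective if and only if no proper finite index subgroup of $\Gamma$ contains $L$. It is injective if and only if, for every homomorphism $\psi$ from $L$ to a finite group, some finite index subgroup $\Gamma'\le\Gamma$ satisfies $L\cap\Gamma'\le\ker\psi$. If it is an isomorphism, then so is $\widehat{L\cap\Gamma'}\to\widehat{\Gamma'}$ for every finite index subgroup $\Gamma'$, because these two groups are corresponding open subgroups.

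\begin{theorem}[{\cite{PT86}; see \cite[Theorem 5.1]{BG04}}]\label{thm:PT}
Let $F_0$ be a finitely generated free group and let $\theta\colon F_0\to Q$ be a surjection. Suppose that $Q$ is finitely presented, has no nontrivial finite quotient, and satisfies $H_2(Q,\ZZ)=0$. Let
$$P=\{(a,b)\in F_0\times F_0\colon\theta(a)=\theta(b)\}.$$
Then $\widehat P\to\widehat{F_0\times F_0}$ is an isomorphism.
\end{theorem}

The group $P$ is generated by the diagonal and the elements $(\rho,1)$, where $\rho$ runs over a finite set of normal generators of $\ker\theta$.

We also use the following observation. If $M\le Q\times Q$ contains the diagonal, then $M'=\{a\colon(a,1)\in M\}$ is normal in $Q$ and
\begin{equation}\label{eq:diagonal}
M=\{(a,b)\colon ab^{-1}\in M'\},\qquad [Q\times Q:M]=[Q:M'].
\end{equation}

\subsection{A Group with Short Roots}\label{sec:short-roots}

For $j\ge0$ put $k_j=(2^{j^2})!$.

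\begin{proposition}\label{prop:Q}
There are a finitely presented $2$-generator group $Q$ and an element $q\in Q$ of infinite order such that:
\begin{enumerate}
\item $q$ normally generates $Q$;
\item for every $j\ge1$ there is $r_j\in Q$ of word length $O(j)$ with $r_j^{k_j}=q$;
\item $Q$ has no nontrivial finite quotient and $H_2(Q,\ZZ)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use four embedding theorems.
\begin{enumerate}
\item[(a)] A group with a recursive presentation on generators $c_1,c_2,\dots$ embeds in a finitely generated recursively presented group in which $c_j$ has length $O(j)$. This is the Higman--Neumann--Neumann construction \cite[Theorem IV.3.1 and its proof]{LS77}. It adds generators $a,b,t$ and relations $t^{-1}at=b$ and $t^{-1}b^{-j}ab^jt=c_ja^{-j}ba^j$.
\item[(b)] A finitely generated recursively presented group embeds in a finitely presented group (Higman; see \cite[Theorem IV.7.1]{LS77}).
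\item[(c)] A finitely presented group embeds in a finitely presented acyclic group \cite{BDM83}.
\item[(d)] A finitely presented group with a given element $w\ne1$ embeds in a finitely presented $2$-generator group that is normally generated by $w$ \cite[Lemma 3.6]{Mil92}.
\end{enumerate}
The additive group $\QQ$ has a recursive presentation on the generators $c_j=1/k_j$. By (a), (b) and (c) it embeds in a finitely presented acyclic group $Q_0$. Homomorphisms between finitely generated groups are Lipschitz, so $c_j$ has length $O(j)$ in $Q_0$. Let $w\in Q_0$ be the image of the rational number $1$, and embed $Q_0$ in a group $Q_1$ as in (d). Since $\QQ$ is divisible, $w$ dies in every finite quotient. Hence $Q_1$ has no nontrivial finite quotient, and in particular it is perfect.

Let $Q\to Q_1$ be the universal central extension. Then $H_1(Q,\ZZ)=H_2(Q,\ZZ)=0$. The kernel $H_2(Q_1,\ZZ)$ is finitely generated, so $Q$ is finitely presented. As $Q_0$ is acyclic, its inclusion in $Q_1$ lifts to $Q$. Let $q$ and $r_j$ be the images of $w$ and $c_j$ under this lift. Then $q$ has infinite order and (2) holds.

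A subgroup of $Q$ that maps onto $Q_1$ contains $[Q,Q]=Q$. Therefore $Q$ is generated by two elements and is normally generated by $q$. Finally $q$ lies in a divisible subgroup, so $Q$ has no nontrivial finite quotient.
\end{proof}

\section{Finite Generation of Equalizers}\label{sec:generation}

Throughout this section and \S\ref{sec:pairs} we fix $G=W\rtimes\Lambda$ and an admissible coloring.

\subsection{Setup}

Let
$$F=\langle x_1,x_2,x_3\mid x_1^2,\ x_2^2,\ x_3^2,\ (x_1x_2)^2\rangle=V*\langle x_3\rangle,\qquad V=\langle x_1,x_2\rangle\cong(\ZZ/2)^2,$$
and let $|f|$ be the word length in $x_1,x_2,x_3$. Exactly $9$ elements of $F$ have length at most $2$.

Define $\alpha\colon G\to F$ by sending each element of $A_i$ to $x_i$, and sending the rest of $S$ and all of $\Lambda$ to $1$. Define $\beta\colon G\to F$ in the same way using the $B_j$. These are homomorphisms by (C1) and $\Lambda$-invariance, and $(\alpha,\beta)\colon G\to F\times F$ is onto. Let $K$ be its kernel.

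Let $X$ be the Cayley graph of $W$, in which $p$ is joined to $ps$ for $s\in S$. The group $G$ acts on $X$ by $(w\tau)\cdot p=w\,\tau(p)$ for $w\in W$ and $\tau\in\Lambda$. We have $\alpha(g\cdot p)=\alpha(g)\alpha(p)$, and likewise for $\beta$. The stabilizer of a vertex $p$ is $p\Lambda p^{-1}\le K$. The \emph{height} of $p$ is $|z(p)|$, where
$$z(p)=\alpha(p)^{-1}\beta(p).$$

\begin{definition}
A subset $U\subseteq F$ is \emph{full} if it contains $1$, satisfies $UV=U$, and spans a connected subgraph of the Cayley graph of $F$. For full $U$, let $X_U$ be the component of $1$ in the subgraph of $X$ spanned by $\{p\colon\alpha(p),\beta(p)\in U\}$.
\end{definition}

Full sets are convex in the following sense:
\begin{equation}\label{eq:convex}
\text{if $f,f'\in U$ and $fx_i$ is closer to $f'$ than $f$ is, then $fx_i\in U$.}
\end{equation}
For $i=1,2$ this follows from $UV=U$. For $i=3$, the edge from $f$ to $fx_3$ separates $f$ from $f'$ in the Cayley graph of $F$, and $U$ is connected.

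\subsection{Lowering Paths}

\begin{lemma}[Lowering Lemma]\label{lem:lowering}
Let $U$ be full. The subgraph $Y_U\subseteq X_U$ spanned by the vertices of height at most $2$ is connected.
\end{lemma}

\begin{proof}
Take a path in $X_U$ with endpoints in $Y_U$ and with maximal height $\ell\ge3$. It suffices to find a path in $X_U$ with the same endpoints and with all heights less than $\ell$.

Let $p\in X_U$ have height $\ell$ and put $z=z(p)$. Then $z(ps)$ equals $x_iz$, $zx_j$ or $z$ according as $s$ lies in $A_i$, $B_j$ or $S_0$. In the first two cases the height changes by exactly $1$. The sets
$$I=\{i\colon|x_iz|<\ell\},\qquad J=\{j\colon|zx_j|<\ell\}$$
are non-empty, and the letters that lower the height at $p$ are those of
$$D=\bigcup_{i\in I}A_i\cup\bigcup_{j\in J}B_j.$$
By \eqref{eq:convex}, $ps\in X_U$ for all $s\in D$. Since $\ell\ge3$, the normal form of $z$ in $V*\langle x_3\rangle$ has at least two syllables. For $i\in I$ and $j\in J$, the letter $x_i$ shortens the first syllable and $x_j$ shortens the last. Thus $|x_izx_j|=\ell-2$.

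\emph{Going around a vertex.} Let $i\in I$ and $j\in J$, and let $s\in A_i$ and $t\in B_j$ be adjacent. Then $ps,\ pst=pts,\ pt$ is a path with heights $\ell-1,\ell-2,\ell-1$. It lies in $X_U$, because $\alpha(pst)=\alpha(ps)$ and $\beta(pst)=\beta(pt)$. By (C2), the union of the graphs $\Gcal_{ij}$ over $I\times J$ is a connected graph with vertex set $D$. So for any $s,s'\in D$, the vertices $ps$ and $ps'$ are joined in $X_U$ below height $\ell$.

\emph{Going under an edge.} Let $h\in S_0$. The set $D$ is the same at $p$ and at $ph$. By (C3) some $s\in D$ commutes with $h$. Then $ps$ and $phs=psh$ are adjacent vertices of $X_U$ of height $\ell-1$.

Now let $p_1,\dots,p_m$ be a maximal run of consecutive vertices of height $\ell$ on our path. The edges within the run have labels in $S_0$. The vertices just before and just after the run are $p_1s$ and $p_ms'$ with $s,s'\in D$. Alternating the two moves joins $p_1s$ to $p_ms'$ below height $\ell$. We do this for every run.
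\end{proof}

\subsection{Counting Generators}

Let $R\le F$, and let $U$ be full with $RU=U$. The group $(\alpha,\beta)^{-1}(R\times R)$ preserves $\{p\colon\alpha(p),\beta(p)\in U\}$. So an element of this group preserves $X_U$ as soon as it carries one vertex of $X_U$ into $X_U$. Put
\begin{align*}
G(R,U)&=\{g\in G\colon\alpha(g),\beta(g)\in R,\ g\cdot X_U=X_U\},\\
N(R,U)&=\{g\in G(R,U)\colon\alpha(g)=\beta(g)\}.
\end{align*}
Suppose that $\Lambda$ has $d$ generators and has $e$ orbits on $S$.

\begin{proposition}\label{prop:count}
If $m=|R\backslash U|$ is finite, then $N(R,U)$ is generated by at most $9m(d+e)$ elements.
\end{proposition}

\begin{proof}
Write $N=N(R,U)$. This group preserves heights, so it acts on $Y_U$. The pairs $(a,b)\in U\times U$ with $|a^{-1}b|\le2$ form at most $9m$ orbits under the diagonal action of $R$. If two vertices $p,p'\in Y_U$ give pairs in the same orbit, then $g=p'p^{-1}$ satisfies $\alpha(g)=\beta(g)\in R$ and $g\cdot p=p'$, so $g\in N$. Hence there is a set $T$ of at most $9m$ representatives for the $N$-orbits of vertices of $Y_U$.

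For $p\in T$, the stabilizer $p\Lambda p^{-1}$ lies in $N$. It has $d$ generators and at most $e$ orbits on the neighbors of $p$ in $Y_U$. For each such orbit choose an element of $N$ that carries a vertex of $T$ into it. Let $N'\le N$ be generated by these elements and these stabilizers. The set $N'\cdot T$ is closed under passing to neighbors in $Y_U$, so by Lemma~\ref{lem:lowering} it contains every vertex of $Y_U$. Given $g\in N$ and $p\in T$, we therefore have $g\cdot p=g'\cdot p$ for some $g'\in N'$. Since $N'$ contains the stabilizer of $p$, we get $g\in N'$.
\end{proof}

The commutator subgroup $F_0=[F,F]$ is torsion-free of index $8$, and $F$ has Euler characteristic $-1/4$. So $F_0$ is free of rank $3$. Put
$$G_0=(\alpha,\beta)^{-1}(F_0\times F_0),\qquad \Delta=\{g\in G_0\colon\alpha(g)=\beta(g)\}.$$
Then $[G:G_0]=64$ and $K\le\Delta\le G_0$.

\begin{corollary}\label{cor:equalizer}
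The group $\Delta$ is finitely generated.
\end{corollary}

\begin{proof}
We have $\Delta=N(F_0,F)$.
\end{proof}

\begin{corollary}\label{cor:axis}
For every $k\in K$ there is a constant $C_k$ with the following property. For every $r\in F_0$ there are an element $u\in G_0$ and a subgroup $N\le\Delta$ such that
\begin{enumerate}
\item $\alpha(u)=r$ and $\beta(u)=1$;
\item $k\in N$ and $uNu^{-1}=N$;
\item $N$ is generated by at most $C_k(|r|+1)$ elements.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose a path in $X$ from $1$ to $k\cdot1$, and a ball $U_0\subset F$ about $1$ containing its images under $\alpha$ and $\beta$. Let $\gamma$ be the vertex set of a geodesic from $1$ to $r$ in $F$. Put $R=\langle r\rangle$ and $U=R(U_0\cup\gamma)V$. Then $U$ is full, $RU=U$, and $|R\backslash U|\le4(|U_0|+|r|+1)$.

Let $N=N(R,U)$. It contains $k$, since $k\cdot1\in X_U$, and (3) follows from Proposition~\ref{prop:count}. In the word read along $\gamma$, replace each $x_i$ by a letter of $A_i$. This gives an element $u\in G(R,U)$ satisfying (1). Since $R$ is abelian, $g\mapsto\alpha(g)\beta(g)^{-1}$ is a homomorphism on $G(R,U)$. Its kernel is $N$, so $u$ normalizes $N$.
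\end{proof}

\section{Profinite Completions}

\subsection{Construction of Grothendieck Pairs}\label{sec:pairs}

Let $Q$ and $q$ be as in Proposition~\ref{prop:Q}, and let $\theta\colon F_0\to Q$ be any surjection. Define
$$L_\theta=\{g\in G_0\colon\theta\alpha(g)=\theta\beta(g)\}.$$
This is the preimage of the fiber product $P$ of Theorem~\ref{thm:PT}. It is also the preimage of the diagonal under the surjection $G_0\to Q\times Q$, so it has infinite index. By \S\ref{sec:PT} it is generated by $\Delta$ and finitely many further elements. Hence it is finitely generated, by Corollary~\ref{cor:equalizer}.

The next lemma is where the short roots are used.

\begin{lemma}\label{lem:normal}
Let $\psi\colon L_\theta\to E$ be a homomorphism to a finite group. Then $K_\psi=K\cap\ker\psi$ is normal in $G_0$.
\end{lemma}

\begin{proof}
Choose $t\in G_0$ with $\theta\alpha(t)=q$ and $\beta(t)=1$. Since $q$ normally generates $Q$, \eqref{eq:diagonal} shows that $t$ and $L_\theta$ generate $G_0$. The group $L_\theta$ normalizes $K_\psi$. So it is enough to show that $\psi(tkt^{-1})$ is conjugate to $\psi(k)$ for every $k\in K$.

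Fix $k$. For each $j$, lift $r_j$ to an element $r\in F_0$ of length $O(j)$, and let $u$ and $N$ be given by Corollary~\ref{cor:axis}. Then $N$ has $O(j)$ generators, with an implied constant independent of $j$. We may therefore fix $j$ so large that
$$|\Hom(N,E)|\le2^{j^2}.$$
Conjugation by $u$ permutes the set $\Hom(N,E)$, so $u^{k_j}$ acts trivially on it. As $k\in N\le\Delta\le L_\theta$, we can apply this to $\psi|_N$ and obtain
$$\psi(u^{k_j}ku^{-k_j})=\psi(k).$$
The element $g=tu^{-k_j}$ satisfies $\theta\alpha(g)=qr_j^{-k_j}=1$ and $\beta(g)=1$, so it lies in $L_\theta$. Hence $\psi(tkt^{-1})=\psi(g)\psi(k)\psi(g)^{-1}$.
\end{proof}

\begin{proposition}\label{prop:iso}
The map $\widehat{L_\theta}\to\widehat{G_0}$ is an isomorphism.
\end{proposition}

\begin{proof}
Surjectivity follows from \eqref{eq:diagonal}, because $Q$ has no nontrivial finite quotient.

For injectivity, let $\psi\colon L_\theta\to E$ with $E$ finite. By Lemma~\ref{lem:normal}, the group $\bar G=G_0/K_\psi$ maps onto $F_0\times F_0$ with finite kernel $\bar K=K/K_\psi$. We first find a finite index subgroup of $\bar G$ that meets $\bar K$ trivially.

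The centralizer $C$ of $\bar K$ has finite index in $\bar G$, and $Z=C\cap\bar K$ is finite and central in $C$. The image of $C$ contains a product $F_1\times F_2$ of finite index subgroups of $F_0$. These are free, so each factor lifts to $C$. The commutator of the lifts is a bimultiplicative map $F_1\times F_2\to Z$. Let $F_1'$ be the kernel of the resulting homomorphism from $F_1$ to the finite group $\Hom(F_2,Z)$. The lifts of $F_1'$ and $F_2$ commute, and their product is the required subgroup. Its preimage $G_1\le G_0$ has finite index and satisfies $G_1\cap K=K_\psi$.

The image $P_1$ of $G_1\cap\ker\psi$ under $(\alpha,\beta)$ has finite index in $P$. By Theorem~\ref{thm:PT} there is a finite index subgroup $M\le F_0\times F_0$ with $M\cap P\le P_1$. Put $G_2=G_1\cap(\alpha,\beta)^{-1}(M)$. If $g\in L_\theta\cap G_2$, then its image lies in $P_1$. So $g=g'k$ with $g'\in G_1\cap\ker\psi$ and $k\in G_1\cap K=K_\psi$. Thus $L_\theta\cap G_2\le\ker\psi$.
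\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $y_1,y_2,y_3$ be a basis of $F_0$. For $m\in\ZZ$, let $\theta_m$ send $y_1,y_2$ to a fixed generating pair of $Q$ and send $y_3$ to $q^m$. Let $\Gamma\le G_0$ have finite index and put $L_m=\Gamma\cap L_{\theta_m}$. This is a finitely generated subgroup of infinite index, and $\widehat{L_m}\to\widehat\Gamma$ is an isomorphism by Proposition~\ref{prop:iso} and \S\ref{sec:PT}.

The group $L_m\cap\ker\beta$ is normal in $\Gamma$. So if $L_m$ and $L_{m'}$ are conjugate in $\Gamma$, then $L_m\cap\ker\beta=L_{m'}\cap\ker\beta$. Let $\omega$ be a word in $y_1,y_2$ representing $q$, and choose $g\in G_0$ with $\alpha(g)=y_3\omega^{-m}$ and $\beta(g)=1$. Some power $g^c$ with $c\ge1$ lies in $\Gamma$, and hence in $L_m\cap\ker\beta$. Then $1=\theta_{m'}\alpha(g^c)=q^{c(m'-m)}$, which forces $m=m'$.
\end{proof}

\subsection{Isomorphism Classes}

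\begin{proposition}\label{prop:classes}
Let $n\ge4$ and let $\Gamma\le\OO^+(n,1;\ZZ)$ have finite index. The finitely generated subgroups $L\le\Gamma$ of a given isomorphism type for which $\widehat L\to\widehat\Gamma$ is an isomorphism lie in finitely many $\Gamma$-conjugacy classes.
\end{proposition}

\begin{proof}
Let $L$ be such a subgroup. Let $\mathcal A$ be the $\ZZ$-span of $\Gamma$ in $M_{n+1}(\ZZ)$. By the Borel density theorem $\Gamma$ acts irreducibly on $\CC^{n+1}$, so $\mathcal A$ has finite index in $M_{n+1}(\ZZ)$. The groups $L$ and $\Gamma$ have the same image modulo every positive integer. Hence the $\ZZ$-span of $L$ is also $\mathcal A$, and only scalar matrices centralize $L$.

Let $\mathbf O$ be the complex orthogonal group of the Lorentz form, let $\mathfrak g$ be its Lie algebra, and let $\mathfrak g_\ZZ$ be the set of integral matrices in $\mathfrak g$. Since $n\ge4$, we have $H^1(\Gamma,\mathfrak g)=0$ by Garland and Raghunathan \cite{GR70}. So the cocycle space $Z^1(\Gamma,\mathfrak g)$ has dimension $\dim\mathfrak g$.

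For a finitely generated subgroup of $\Gamma$, the cocycles are the solutions of a system of integral linear equations in finitely many unknowns. So the cocycle spaces with values in $\mathfrak g$ and in $\mathfrak g_\ZZ/p\mathfrak g_\ZZ$ have the same dimension for almost all primes $p$. Cocycles with values in a finite module extend uniquely to the profinite completion. It follows that $\dim Z^1(L,\mathfrak g)=\dim\mathfrak g$.

The space $Z^1(L,\mathfrak g)$ contains the Zariski tangent space of the variety $\Hom(L,\mathbf O)$ at the inclusion \cite{Wei64}. The $\mathbf O$-orbit of the inclusion has dimension $\dim\mathfrak g$, so it is Zariski open. A variety has only finitely many open orbits. Hence our subgroups lie in finitely many $\mathbf O$-conjugacy classes.

If $g\in\mathbf O$ conjugates one of our subgroups to another, then it lies in the normalizer $\mathcal N$ of $\mathcal A$ in $\mathbf O$. It remains to see that $[\mathcal N:\Gamma]$ is finite. An element $g\in\mathcal N$ normalizes $M_{n+1}(\RR)$, so by the Skolem--Noether theorem $g=cg'$ with $c\in\CC^\times$ and $g'$ real. The matrix $g'$ multiplies the form by $c^{-2}$, and this number is positive because the signature is $(n,1)$. Thus $\mathcal N\le\OO(n,1)$. The group $\mathcal N$ acts on the lattice $\mathcal A$ with kernel $\{\pm1\}$, so it is discrete. A discrete group containing a lattice contains it with finite index.
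\end{proof}

\section{The Case of $\Hcal^5$}\label{sec:five}

\subsection{Fundamental Domain}

Identify the quaternions with $\RR^4$, with standard basis $e_1,\dots,e_4$, and let
$$\Ocal=\ZZ^4\cup(\ZZ+\tfrac12)^4$$
be the Hurwitz order. In the upper half-space model of $\Hcal^5$, place a hemisphere of radius $1/\sqrt2$ at every point of $\Ocal$. Squared distances in $\Ocal$ are integers. So two of these hemispheres are orthogonal when their centers are at distance $1$, and are disjoint in $\Hcal^5$ otherwise.

The region $\Pi$ above all the hemispheres is therefore a right-angled polyhedron. Its adjacency graph $\Gcal$ has vertex set $S=\Ocal$, with edges joining points at distance $1$. The reflections in its sides generate a discrete group with fundamental domain $\Pi$, and this group is the right-angled Coxeter group $W$ of $\Gcal$ \cite[Chapter 5, \S1]{VS93}. Let $\Lambda$ be the group of translations by $12\ZZ^4$. It preserves $\Pi$, so $W$ and $\Lambda$ generate a discrete group $G=W\rtimes\Lambda$.

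\begin{lemma}
The group $G$ is conjugate to a finite index subgroup of $\OO^+(5,1;\ZZ)$.
\end{lemma}

\begin{proof}
The part of $\Pi$ above $[0,12]^4$ is a finite-sided fundamental polyhedron for $G$. The lattice $\Ocal$ has covering radius $1/\sqrt2$ \cite[Chapter 4]{CS99}. So this polyhedron meets the sphere at infinity only in $\infty$ and in finitely many deep holes of $\Ocal$. Hence it has finite volume.

Multiplication by the quaternion $1+i$ carries our hemispheres to the unit hemispheres centered at the points of $D_4=\{v\in\ZZ^4\colon|v|^2\text{ is even}\}$. Pass to the hyperboloid model by sending a boundary point $y\in\RR^4$ to the isotropic vector $(y,\frac{|y|^2-1}2,\frac{|y|^2+1}2)$. The hemisphere at $v\in D_4$ becomes the hyperplane orthogonal to $(v,\frac{|v|^2}2-1,\frac{|v|^2}2)$. This is an integral vector of norm $1$, so the reflection is integral. Translation by $v\in D_4$ becomes
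$$(y,a,b)\mapsto\bigl(y+(b-a)v,\ a+c,\ b+c\bigr),\qquad c=y\cdot v+(b-a)\tfrac{|v|^2}2,$$
which is also integral.
\end{proof}

\subsection{The Coloring}

Call $x\in\ZZ^4$ \emph{even} or \emph{odd} according to the parity of the sum of its coordinates. Define
$$\xi(x)=\begin{cases}x_1+x_3,&x_4\equiv1\pmod 4,\\ x_1-x_3,&\text{otherwise,}\end{cases}\qquad
\eta(x)=\begin{cases}x_2+x_3,&x_4\equiv3\pmod 4,\\ x_2-x_3,&\text{otherwise,}\end{cases}$$
where in this subsection $x_1,\dots,x_4$ denote coordinates. Put $S_0=(\ZZ+\frac12)^4$ and
$$A_i=\{x\text{ even}\colon\xi(x)\equiv i\bmod3\},\qquad B_j=\{x\text{ odd}\colon\eta(x)\equiv j\bmod3\}.$$
These sets are invariant under $\Lambda$.

\begin{proposition}
This coloring is admissible.
\end{proposition}

\begin{proof}
Two points of $\ZZ^4$ of the same parity are never adjacent, which gives (C1).

A point of $S_0$ is adjacent to all $16$ vertices of the unit cube around it. Restrict to the facet of this cube on which $x_4$ is even. There $\xi=x_1-x_3$ takes three consecutive values, and we can make a vertex even by changing $x_2$. So the cube meets every $A_i$, which gives (C3).

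For (C2), fix $i$ and $j$. The graph $\Gcal_{ij}$ is the subgraph of the grid $\ZZ^4$ spanned by $A_i\cup B_j$. For integers $t,c,d$ with $c\equiv i$ and $d\equiv j\pmod3$, let the \emph{thread} $T(t,c,d)$ be the set of $x\in\ZZ^4$ with $x_4=t$ that satisfy one of the conditions
$$x\text{ even},\ \ \xi(x)=c,\ \ |\eta(x)-d|\le1;\qquad\qquad x\text{ odd},\ \ \eta(x)=d,\ \ |\xi(x)-c|\le1.$$
The threads partition $A_i\cup B_j$. Note that a point with $x_4=t$ and $(\xi,\eta)=(c,d)$ lies in $T(t,c,d)$ whatever its parity.

\emph{Each thread is connected.} If $t$ is odd, change the signs of $x_1,\xi,c$ or of $x_2,\eta,d$, so that $\xi=x_1-x_3$ and $\eta=x_2-x_3$ on the layer $x_4=t$. A point of this layer is then determined modulo $(2,2,2,0)$ by $\xi$, $\eta$ and its parity. Start at an even point $p$ with $(\xi,\eta)=(c,d)$ and take the steps $e_1,e_3,e_2,e_2,e_3,e_1$. We arrive at $p+(2,2,2,0)$. Before that, the parities alternate and $(\xi-c,\eta-d)$ takes the values
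$$(0,0),\quad(1,0),\quad(0,-1),\quad(0,0),\quad(0,1),\quad(-1,0).$$
These are exactly the six types of point in the thread. Repeating the steps in both directions gives a path through the whole thread.

\emph{Links between layers.} Let $t'$ be even and let $t=t'\pm1$. For $m\in\ZZ$ the point $(c+m,d+m,m,t')$ lies in $T(t',c,d)$ and is adjacent to
$$p_m=(c+m,\ d+m,\ m,\ t).$$
The parity of $p_m$ alternates with $m$.

Suppose that $t\equiv1\pmod4$, and let $c'\equiv i\pmod 3$. We have $\xi(p_m)=c+2m$ and $\eta(p_m)=d$. If $c'-c$ is even, some $p_m$ has $\xi=c'$. Otherwise two consecutive $p_m$ have $\xi=c'-1$ and $\xi=c'+1$, and one of them is odd. In both cases some $p_m$ lies in $T(t,c',d)$. So $T(t',c,d)$ is joined to $T(t,c',d)$ for all $c,c'$.

Suppose that $t\equiv3\pmod4$. Now $\xi(p_m)=c$ and $\eta(p_m)=d+2m$. The same argument, with ``even'' in place of ``odd'' for the chosen point, joins $T(t',c,d)$ to $T(t,c,d')$ for all $d,d'$.

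Every even layer has one neighboring layer of each kind. The first lets us change $c$ and the second lets us change $d$, so all threads of an even layer lie in one component. Every thread of an odd layer is joined to both neighboring layers. Hence $\Gcal_{ij}$ is connected.
\end{proof}

Together with Theorem~\ref{thm:criterion} and Proposition~\ref{prop:classes}, this proves Theorem~\ref{thm:main} for $n=5$.

\section{The Case of $\Hcal^8$}\label{sec:eight}

\subsection{Fundamental Domain}

Let $S$ be the set of $240$ roots of the lattice $E_8$. The odd unimodular lattice $E_8\oplus\langle-1\rangle$ is isometric to $\ZZ^{8,1}$. For $r,s\in S$, its vectors $(r,1)$ and $(s,1)$ have inner product $r\cdot s-1$. So these vectors have norm $1$, and two distinct ones define orthogonal hyperplanes of $\Hcal^8$ if $r\cdot s=1$ and disjoint hyperplanes otherwise.

In the projective ball model, the right-angled polytope bounded by these hyperplanes is given by $x\cdot r\le1$ for $r\in S$. This is the Voronoi cell of $E_8$. It lies in the closed unit ball, because $E_8$ has covering radius $1$ \cite[Chapters 4 and 21]{CS99}. Hence it has finite volume, and its reflection group $W$ has finite index in $\OO^+(8,1;\ZZ)$. We take $\Lambda=1$ and $G=W$. The graph $\Gcal$ joins two roots when their inner product is $1$.

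\subsection{The Coloring}

We use the model $E_8=\{(x,y)\in\Ocal^2\colon x-y\in(1+i)\Ocal\}$. Put
$$\Phi=\{\pm e_a\pm e_b\colon a<b\},\qquad T_1=\{\pm e_a\},\qquad T_2=\{\pm\tfrac12\}^4,\qquad T=T_1\cup T_2=\Ocal^\times.$$
The roots are $(x,0)$ and $(0,x)$ for $x\in\Phi$, together with $(u,\varepsilon u)$ for $u\in T$ and $\varepsilon\in T_1$.

Assign signs to the edges of the complete graph on $\{1,2,3,4\}$ by $\sigma_{34}=-1$ and $\sigma_{ab}=1$ otherwise. Split $\Phi$ into
$$\Phi_1=\{\pm(e_a+\sigma_{ab}e_b)\},\qquad\Phi_2=\{\pm(e_a-\sigma_{ab}e_b)\}.$$
For $i,j\in\{1,2\}$ put
\begin{align*}
A_i&=\{(x,0)\colon x\in\Phi_i\},& A_3&=\{(0,x)\colon x\in\Phi\},\\
B_j&=\{(u,u)\colon u\in T_j\},& B_3&=\{(u,-u)\colon u\in T\},
\end{align*}
and let $S_0$ consist of the remaining $144$ roots.

\begin{proposition}
This coloring is admissible.
\end{proposition}

\begin{proof}
The set $A_3$ is orthogonal to $A_1\cup A_2$, and $B_3$ is orthogonal to $B_1\cup B_2$. This gives (C1).

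For $\Phi'\subseteq\Phi$ and $T'\subseteq T$, let $J(\Phi',T')$ be the bipartite graph that joins $x\in\Phi'$ to $u\in T'$ when $x\cdot u=1$. We claim that $J(\Phi_i,T_j)$ is connected for $i,j\in\{1,2\}$. Write $\Phi_i=\{\pm(e_a+\kappa_{ab}e_b)\}$, where $\kappa=\pm\sigma$. Each of the signings $\sigma$ and $-\sigma$ has a triangle whose signs have product $-1$, namely $134$ and $123$ respectively.

In $J(\Phi_i,T_1)$, the vertex $\pm(e_a+\kappa_{ab}e_b)$ links $\pm e_a$ to $\pm\kappa_{ab}e_b$. Going around a negative triangle leads from some $e_a$ to $-e_a$. Hence this graph is connected.

In $J(\Phi_i,T_2)$, a vertex $u$ has a neighbor unless $4u_au_b=-\kappa_{ab}$ for all $a<b$. That is impossible, since $-\kappa$ has a negative triangle. Two elements of $\Phi_i$ have a common neighbor whenever they have opposite signs in no coordinate. So any $x\in\Phi_i$ is linked to at least one of $\pm x'$ for each $x'\in\Phi_i$. Also $x$ and $-x$ are both linked to an element of $\Phi_i$ with complementary support. This proves the claim.

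For $i,j\in\{1,2\}$ we have
$$\Gcal_{ij}\cong J(\Phi_i,T_j),\quad\Gcal_{i3}\cong J(\Phi_i,T),\quad\Gcal_{3j}\cong J(\Phi,T_j),\quad\Gcal_{33}\cong J(\Phi,T),$$
where the last isomorphism sends $(u,-u)$ to $-u$. Each of these is an overlapping union of the four connected graphs above, which gives (C2).

The claim also shows that every element of $T$ has neighbors in both $\Phi_1$ and $\Phi_2$. So every root $(u,\varepsilon u)$ has a neighbor in each of $A_1,A_2,A_3$. This gives (C3).
\end{proof}

Together with Theorem~\ref{thm:criterion} and Proposition~\ref{prop:classes}, this proves Theorem~\ref{thm:main} for $n=8$.

\section{Additional Questions}\label{sec:questions}

\subsection{Other Lattices}

Theorem~\ref{thm:main} and the results in dimension $3$ show that Grothendieck rigidity of finite volume hyperbolic manifolds first fails in dimension $4$ or $5$. We have not found an admissible coloring in dimension $4$.

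\begin{question}
Is every lattice in $\operatorname{Isom}(\Hcal^4)$ Grothendieck rigid?
\end{question}

\begin{question}
Is there a closed real hyperbolic manifold whose fundamental group is not profinitely rigid?
\end{question}

\subsection{Finite Presentations}

The Lowering Lemma controls generators but says nothing about relations.

\begin{question}
Are the lattices of Theorem~\ref{thm:main} determined by their profinite completions among finitely presented residually finite groups?
\end{question}

\begin{thebibliography}{BMRS20}

\bibitem[ALR01]{ALR01} I. Agol, D. D. Long and A. W. Reid, \emph{The Bianchi groups are separable on geometrically finite subgroups}, Ann. of Math. 153 (2001), 599--621.

\bibitem[BB97]{BB97} M. Bestvina and N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997), 445--470.

\bibitem[BDM83]{BDM83} G. Baumslag, E. Dyer and C. F. Miller III, \emph{On the integral homology of finitely presented groups}, Topology 22 (1983), 27--46.

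\bibitem[BG04]{BG04} M. R. Bridson and F. J. Grunewald, \emph{Grothendieck's problems concerning profinite completions and representations of groups}, Ann. of Math. 160 (2004), 359--373.

\bibitem[BL00]{BL00} H. Bass and A. Lubotzky, \emph{Nonarithmetic superrigid groups: counterexamples to Platonov's conjecture}, Ann. of Math. 151 (2000), 1151--1173.

\bibitem[BMRS20]{BMRS20} M. R. Bridson, D. B. McReynolds, A. W. Reid and R. Spitler, \emph{Absolute profinite rigidity and hyperbolic geometry}, Ann. of Math. 192 (2020), 679--719.

\bibitem[CS99]{CS99} J. H. Conway and N. J. A. Sloane, \emph{Sphere Packings, Lattices and Groups}, 3rd ed., Springer, 1999.

\bibitem[Dul26]{Dul26} B. Dular, \emph{A surface-group action on real-hyperbolic space with no Cannon--Thurston map}, arXiv:2611.03855.

\bibitem[GR70]{GR70} H. Garland and M. S. Raghunathan, \emph{Fundamental domains for lattices in ($\RR$-)rank 1 semisimple Lie groups}, Ann. of Math. 92 (1970), 279--326.

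\bibitem[Gro70]{Gro70} A. Grothendieck, \emph{Repr\'esentations lin\'eaires et compactification profinie des groupes discrets}, Manuscripta Math. 2 (1970), 375--396.

\bibitem[IMM24]{IMM24} G. Italiano, B. Martelli and M. Migliorini, \emph{Hyperbolic manifolds that fibre algebraically up to dimension 8}, J. Inst. Math. Jussieu 23 (2024).

\bibitem[JNW21]{JNW21} K. Jankiewicz, S. Norin and D. T. Wise, \emph{Virtually fibering right-angled Coxeter groups}, J. Inst. Math. Jussieu 20 (2021), 957--987.

\bibitem[Kap05]{Kap05} M. Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. 9 (2005), 1915--1951.

\bibitem[LR11]{LR11} D. D. Long and A. W. Reid, \emph{Grothendieck's problem for 3-manifold groups}, Groups Geom. Dyn. 5 (2011), 479--499.

\bibitem[LS77]{LS77} R. C. Lyndon and P. E. Schupp, \emph{Combinatorial Group Theory}, Springer, 1977.

\bibitem[Mil92]{Mil92} C. F. Miller III, \emph{Decision problems for groups: survey and reflections}, in Algorithms and Classification in Combinatorial Group Theory, MSRI Publ. 23, Springer, 1992, 1--59.

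\bibitem[Pre26]{Pre26} \emph{A real hyperbolic convex cocompact group with a free subgroup without Cannon--Thurston map and another free subgroup with proper conjugation}, preprint, arXiv:2612.12693.

\bibitem[PT86]{PT86} V. P. Platonov and O. I. Tavgen, \emph{On Grothendieck's problem of profinite completions of groups}, Soviet Math. Dokl. 33 (1986), 822--825.

\bibitem[PV05]{PV05} L. Potyagailo and E. Vinberg, \emph{On right-angled reflection groups in hyperbolic spaces}, Comment. Math. Helv. 80 (2005), 63--73.

\bibitem[Rei18]{Rei18} A. W. Reid, \emph{Profinite rigidity}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro 2018, Vol. II.

\bibitem[Sto19]{Sto19} M. Stover, \emph{Lattices in $\mathrm{PU}(n,1)$ that are not profinitely rigid}, Proc. Amer. Math. Soc. 147 (2019), 5055--5062.

\bibitem[Sun19]{Sun19} H. Sun, \emph{Non-LERFness of arithmetic hyperbolic manifold groups and mixed 3-manifold groups}, Duke Math. J. 168 (2019), 655--696.

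\bibitem[Sun23]{Sun23} H. Sun, \emph{All finitely generated 3-manifold groups are Grothendieck rigid}, Groups Geom. Dyn. 17 (2023).

\bibitem[VS93]{VS93} E. B. Vinberg and O. V. Shvartsman, \emph{Discrete groups of motions of spaces of constant curvature}, in Geometry II, Encyclopaedia Math. Sci. 29, Springer, 1993, 139--248.

\bibitem[Wei64]{Wei64} A. Weil, \emph{Remarks on the cohomology of groups}, Ann. of Math. 80 (1964), 149--157.

\end{thebibliography}

\end{document}
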